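\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\cH}{{\cal H}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cM}{{\cal M}}
\DeclareMathOperator{\Res}{Res}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\em #1.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Maximally superintegrable rational potentials\\[4pt]
on N-dimensional curved spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
\noindent
All real rational potentials on the $N$D sphere and Euclidean space,
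$N\ge2$, that admit $2N-1$ independent algebraic integrals of motion are
determined. The integrals may have any order, and neither separability
nor symmetry is assumed. On the sphere, the potential must be a
superposition of Higgs oscillators whose centres form the root system of
a finite reflection group, with invariant strengths; the
Smorodinsky--Winternitz system is the case of orthogonal roots. On the
Euclidean space, it must be a Calogero--Moser potential plus either a
linear term or an oscillator with commensurate frequencies. On the
hyperbolic space, the spherical answer persists for potentials without
horospherical poles. It is also shown that a rational homogeneous
potential of degree $k$, $|k|\ge3$, with a non-isotropic proper Darboux
point is never maximally superintegrable in this sense.
\end{abstract}

\bigskip

\noindent
Classifications of superintegrable systems usually fix the order of the
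integrals in the momenta, or a coordinate system in which the potential
separates. Second-order systems are well understood in low
dimensions~\cite{Evans,MPW} and are being classified in arbitrary
dimension~\cite{KSV,GGK}. Results for integrals of any order concern 2D
potentials that separate in polar~\cite{GK,EWY} or
Cartesian~\cite{MP} coordinates, or give necessary conditions for special
families~\cite{MPY,MPY2}. On the other hand, many higher-order examples
are known. They include the rational Calogero--Moser
systems~\cite{Woj,CFS}, the anisotropic oscillators with centrifugal
terms~\cite{EV,RTW}, and the angular and curved Calogero--Moser
systems~\cite{HNY,FH,HLN}.

The basic curved example is the Smorodinsky--Winternitz (SW) potential
\begin{equation}
\cU=\beta_0\,\frac{\sum_{i=1}^Nx_i^2}{x_0^2}+\sum_{i=1}^N\frac{\beta_i}{x_i^2}
\qquad\quad x_0^2+\ka\sum_{i=1}^Nx_i^2=1
\label{sw}
\end{equation}
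written in Weierstrass coordinates $x=(x_0,\dots,x_N)$ on the space of
constant curvature $\ka$. Ballesteros, Herranz, Santander and
Sanz-Gil~\cite[theorem 2]{BHSS} showed that it has $2N-1$ independent
integrals, and observed that on the sphere it consists of $N+1$ Higgs
oscillators~\cite{Higgs} with mutually orthogonal centres. By the results
of~\cite{FH,HLN}, the centres can be placed on other root systems, and a
uniqueness property of such potentials among deformations of the
oscillator and Coulomb systems is indicated in~\cite{HLN,CHLN}. The
closest converse theorem known to us is quantum and flat.
Taniguchi~\cite{Tan} assumes inverse-square poles with generic couplings
along an irreducible arrangement of real hyperplanes, and deduces from a
non-trivial commuting operator with constant principal symbol that the
reflections in them generate a finite group.

The purpose of this paper is to replace the maximal superintegrability
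theorem of~\cite{BHSS} by a necessary and sufficient condition on an
arbitrary real rational potential. The shape, order and position of the
poles will all be derived.

Let $N\ge2$ throughout, and let $\Sigma$ be the complexified
configuration space. A dot denotes the standard complex bilinear form.
For $\ka=0$ we put $x_0=1$ and $q=(x_1,\dots,x_N)\in\Sigma=\CC^N$. For
$\ka\ne0$ we put
\begin{equation}
X=(x_0,\sqrt\ka\,x_1,\dots,\sqrt\ka\,x_N)\qquad
\Sigma=\{X\cdot X=1\}\qquad \dd s^2=\ka^{-1}\dd X\cdot\dd X .
\end{equation}
Consider $\cH=\cT+\cU$, where $\cT$ is the kinetic energy and $\cU$ is a
rational function on $\Sigma$. We call $\cU$ {\em real} if it is real
for real $x$. We call $\cH$, or $\cU$, {\em maximally superintegrable}
(MS) if $\cH$ has $2N-1$ functionally independent integrals that are
rational on $T^*\Sigma$. No involution condition is imposed. Allowing
algebraic integrals gives the same notion, because the coefficients of
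the minimal polynomial of an integral are integrals. Recall that
functional and algebraic independence agree for algebraic functions.
Rescaling the momenta shows that the MS property is unchanged when $\cU$
or the metric is multiplied by a non-zero constant; we use this freely.

A {\em pole} of $\cU$ is an irreducible component of its polar divisor
in $\Sigma$. A {\em hyperplane} is the zero set in $\Sigma$ of
$\ell=a\cdot X$, or of $\ell=a\cdot q-c$ if $\ka=0$, where $a\neq0$ is
complex. It is {\em isotropic} if $a\cdot a=0$. Hyperplanes are smooth.
They are also irreducible, except that for $N=2$, $\ka\ne0$ an isotropic
one consists of two disjoint lines. A pole is {\em horospherical} if it
lies in an isotropic hyperplane whose equation is real in $x$. This can
only happen for $\ka<0$, where the real level sets of such an $\ell$ are
horospheres.

By a {\em root system} we mean a finite set $R\subset\RR^n$ of unit
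vectors that is preserved by the reflections $s_a(v)=v-2(a\cdot v)a$,
$a\in R$. It need not span $\RR^n$ and may be empty. The $s_a$ generate
a finite group $W$. For non-zero $W$-invariant complex couplings
$\beta_a$ let
\begin{equation}
V_R(v)=\sum_{a\in R/\pm}\frac{\beta_a}{(a\cdot v)^2}.
\end{equation}
The potentials that will appear are
\begin{align}
\ka\ne0:\qquad&\cU=c+V_R(X)&&R\subset\RR^{N+1}\label{cur}\\
\ka=0:\qquad&\cU=c+V_R(q)+b\cdot q&&R\subset\RR^N,\quad b\in\RR^N,\quad b\perp R\label{lin}\\
\ka=0:\qquad&\cU=c+V_R(q)+\frac\lambda2\sum_{i=1}^r n_i^2\,q^{(i)}\!\cdot q^{(i)}
&&R\subset E_1\cup\dots\cup E_r .\label{osc}
\end{align}
In (\ref{osc}), $q^{(i)}$ are the components of $q$ in an orthogonal
decomposition $\RR^N=E_1\oplus\dots\oplus E_r$, the $n_i$ are positive
integers and $\lambda\ne0$. The SW potential (\ref{sw}) is obtained when
$R$ consists of coordinate vectors and their opposites.

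The next statement is essentially known~\cite{Woj,CFS,EV,RTW,FH,HLN}. We
include a proof by the usual $sl(2)$ method (compare~\cite{HLNS}) so as
to cover all the cases needed.

\begin{stm}{Proposition 1}
The potentials (\ref{cur})--(\ref{osc}) are MS, and the $2N-1$ integrals
can be chosen polynomial in the momenta.
\end{stm}

\begin{pf}
Let $R\subset\RR^n$ and let $\sigma_1,\dots,\sigma_n$ be homogeneous
generators of the $W$-invariant polynomials, of degrees $d_j$. They are
independent and their only common zero is the origin. We use the
following theorem~\cite{Heck,Eti}: $h=\frac12p\cdot p+V_R(q)$ has
integrals $I_1,\dots,I_n$, where $I_j$ is a homogeneous polynomial of
degree $d_j$ in the $p_i$ and the $1/(a\cdot q)$, whose part free of the
$1/(a\cdot q)$ is $\sigma_j(p)$.

The functions $h$, $D=q\cdot p$ and $K=\frac12q\cdot q$ span $sl(2)$.
Put $\Phi_j(u)=I_j(q,p+uq)$. Applying the canonical map $p\mapsto p+uq$
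to $\{I_j,h\}=0$ and $\{D,I_j\}=d_jI_j$ gives
\begin{equation}
\{K,\Phi_j\}=\Phi_j'\qquad \{D,\Phi_j\}=d_j\Phi_j-2u\Phi_j'\qquad
\{\Phi_j,h\}=d_ju\Phi_j-u^2\Phi_j' .
\label{sl2}
\end{equation}
This is the action of $sl(2)$ on binary forms of degree $d_j$. Under
$(q,p)\mapsto(sq,sp)$ we have $s^{-d_j}\Phi_j\to\sigma_j(p+uq)$ as
$s\to\infty$. Hence the $2n$ functions $I_j$, $J_j=\Phi_j'(0)$ are
independent, and so are the $\Phi_j(\pm u)$ for fixed $u\ne0$. If
$n\ge2$, it also follows that the forms $\Phi_j$ generically have no
common zero on the projective line.

For (\ref{cur}) take $n=N+1$. The closure of the image of
$(\Phi_1,\dots,\Phi_n)$ is an $SL(2,\CC)$-invariant variety of dimension
$2n$. A tuple of binary forms with no common zero is stable by the
Hilbert--Mumford criterion. Stable orbits have dimension 3 and are
separated by invariant polynomials~\cite{GIT}. So the joint invariants
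of the $\Phi_j$ give $2n-3=2N-1$ independent functions commuting with
$K,D,h$. Commuting with $K$ and $D$, they depend neither on the radius
nor on its momentum, so they are functions on $T^*\Sigma$. They commute
with $2Kh-\frac12D^2$, which is the Hamiltonian of $V_R$ on $\Sigma$.

For (\ref{lin}) with $b=0$ we have $\dot J_j=d_jI_j$. The required
integrals are the $I_j$ and $\dot J_1J_j-\dot J_jJ_1$, $j\ge2$. If
$b\neq0$, take the first axis along $b$, construct $I_j,J_j$ ($j\ge2$)
on $b^\perp$, and use the same formulas with
$I_1=\frac12p_1^2+b\cdot q$ and $J_1=p_1$.

For (\ref{osc}), construct the $\Phi_j$ on each $E_i$ and evaluate them
at $u=\pm\ii n_i\sqrt\lambda$. By (\ref{sl2}) this gives $2N$
independent functions with
$\dot B_j^\pm=\pm\ii m_j\sqrt\lambda\,B_j^\pm$, where the $m_j$ are
positive integers. Take the $B_j^+B_j^-$ together with
$(B_1^+)^{m_j}(B_j^-)^{m_1}$, $j\ge2$.
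\end{pf}

Our main result is the converse.

\begin{stm}{Theorem 2}
Let $N\ge2$ and let $\cU$ be a real rational potential.

\noindent
(i) For $\ka>0$, $\cU$ is MS if and only if it has the form (\ref{cur}).

\noindent
(ii) For $\ka=0$, $\cU$ is MS if and only if, after a translation, it has
the form (\ref{lin}) or (\ref{osc}).

\noindent
(iii) For $\ka<0$, if $\cU$ has no horospherical pole, it is MS if and
only if, after a real isometry, it has the form (\ref{cur}). If $\cU$ is
MS and has horospherical poles, then after a real isometry it is the sum
of a real potential (\ref{cur}) and a $W$-invariant function all of
whose poles are horospherical.
\end{stm}

On the unit sphere $(a\cdot X)^{-2}=1+\tan^2r_a$, where $r_a$ is the
distance to $a$. So every MS real rational potential there is a
superposition of Higgs oscillators, up to a constant. A superposition
$\sum\beta_a\tan^2r_a$, with non-zero strengths and distinct,
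non-antipodal centres, is MS exactly when the centres and their
antipodes form a root system and the strengths are invariant. If the
centres are linearly independent, they must be orthogonal, which
singles out the SW system.

The proof takes limits of $\cH$ and studies their trajectories in
complex time. The first tool is a form of Ziglin's lemma~\cite{Zig}.

\begin{stm}{Lemma 3}
Let a rational vector field on an irreducible variety $Y$ depend
rationally on a parameter $\ep$, with no pole along $\ep=0$. Suppose it
has $r$ integrals in $\CC(Y)(\ep)$ that are independent over $\CC(\ep)$.
Then it has $r$ such integrals whose restrictions to $\ep=0$ are defined
and independent.
\end{stm}

\begin{pf}
Let $\KK\subset\CC(Y)(\ep)$ be the field of integrals, and let
$\KK_0\subset\CC(Y)$ be its residue field at $\ep=0$. A polynomial
relation over $\KK$ among elements of $\CC(Y)$ can be multiplied by a
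power of $\ep$ so that it reduces to a non-trivial relation over
$\KK_0$. Hence the transcendence degree of $\CC(Y)/\KK_0$ is at most that
of $\CC(Y)(\ep)/\KK$, which is at most $\dim Y-r$.
\end{pf}

Every $o\in\Sigma$ is the origin of rational coordinates $q$ in which
\begin{equation}
\cH=\tfrac12\rho(q)^2\,p\cdot p+\cU(q).
\label{chart}
\end{equation}
For $\ka=0$ take $\rho=1$. For $\ka\ne0$ use the metric
$\dd X\cdot\dd X$, and take $\rho=1+\frac14q\cdot q$ and
$X=\rho^{-1}(2-\rho,q)$ in an orthonormal basis starting with $o$. Write
$\cU(\ep q)=\ep^k(\cU_o(q)+O(\ep))$ with $\cU_o\ne0$. The {\em leading
part} $\cU_o$ is a homogeneous rational function on $T_o\Sigma$,
independent of the choice of coordinates. If $F$ is an integral of
$\cH$, then $F(\ep^2q,\ep^kp)$ is an integral of
$\ep^{-2k}\cH(\ep^2q,\ep^kp)$. Lemma~3 therefore gives
\begin{equation}
\cU\mbox{ is MS}\quad\Longrightarrow\quad
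\cU_o\mbox{ is MS on the flat space }T_o\Sigma .
\label{zoom}
\end{equation}
For $\ka=0$, replacing $\ep$ by $1/\ep$ shows that the homogeneous part
of highest degree of $\cU$ is MS as well.

The next lemma applies to every trajectory, including those on which
the integrals are singular or dependent.

\begin{stm}{Lemma 4}
Let $\cD$ be a regular vector field on a smooth irreducible affine
variety $Y$, with $\dim Y-1$ independent rational integrals $F_j$. Let
$\gamma$ be the germ of its trajectory at a point $Q$, and let $s$ be a
regular function with $\cD s(Q)\ne0$.

\noindent
(i) Along $\gamma$, every regular function is an algebraic function of $s$.

\noindent
(ii) If $1=\cD f+\sum_ic_i\,\cD f_i/f_i$ for some rational $f,f_i$ and
constants $c_i$, then along $\gamma$ the time $t$ is an elementary
function of $s$.
\end{stm}

\begin{pf}
Complete $s$ to local coordinates $(s,\xi)$ by regular functions
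vanishing at $Q$. Let $\Gamma(s,\xi)$ be the point with first coordinate
$s$ on the trajectory through the point $(s(Q),\xi)$. Then $\Gamma$ is a
local biholomorphism, $\gamma=\Gamma(\cdot,0)$, and $\cD$ pulls back to
$(\cD s)\,\partial_s$. The meromorphic function $F_j\circ\Gamma$ does not
depend on $s$. It thus equals the restriction of $F_j$ to $s=s(Q)$,
which is algebraic in $\xi$. Since $s$ and the $F_j$ form a
transcendence basis of $\CC(Y)$, the function $g\circ\Gamma$ is
algebraic over $\CC(s,\xi)$ for every $g\in\CC(Y)$. Holomorphic
algebraic functions remain algebraic under differentiation and under
restriction to coordinate hyperplanes. So, for regular $g$, all Taylor
coefficients of $g\circ\Gamma$ in $\xi$ are algebraic in $s$. This
proves (i).

For (ii), put $\xi=\ep\xi_0$ with $\xi_0$ generic. Then $f\circ\Gamma$
and $f_i\circ\Gamma$ become Laurent series in $\ep$ whose coefficients
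are algebraic in $s$. Let $g$ be the constant term of the first, and let
$g_i$ be the lowest non-zero coefficients of the others. The constant
term of the identity
$1/\cD s=\partial_sf+\sum c_i\,\partial_sf_i/f_i$ is
$\dd t/\dd s=g'+\sum c_ig_i'/g_i$.
\end{pf}

We combine this with Chebyshev's theorem on binomial
differentials~\cite{Ritt}, which was applied to separable
superintegrable systems in~\cite{GT}. The case we need is
\begin{equation}
\int\frac{\dd s}{\sqrt{A+Bs^k}}\quad\mbox{is not elementary if }
AB\ne0,\ k\in\mathbb Z,\ |k|\ge3 .
\label{cheb}
\end{equation}
For homogeneous potentials with $|k|\ge3$, the differential Galois
conditions of~\cite{MPY} allow infinitely many values of the Hessian
eigenvalues at a Darboux point. For rational integrals, the following
result excludes all of them at a non-isotropic one.

\begin{stm}{Proposition 5}
Let $V$ be a rational function on $\CC^N$, $N\ge2$, homogeneous of degree
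$k$ with $|k|\ge3$. Suppose that $V$ is regular at a point $e$ with
$e\cdot e=1$, $V(e)\ne0$ and $\nabla V(e)\in\CC e$. Then $V$ is not MS.
\end{stm}

\begin{pf}
Suppose it is. For generic $E\ne0$, the Hamiltonian vector field $\cD$
on $Y=\{\frac12p\cdot p+V=E\}$ has independent rational integrals
$F_1,\dots,F_{2N-2}$. The variety $Y$ is smooth, irreducible and {\em
rational}, because its equation
$$
(p_1+\ii p_2)(p_1-\ii p_2)=2(E-V)-p_3^2-\dots-p_N^2
$$
can be solved for $p_1-\ii p_2$. On $Y$ consider
$$
\theta=\frac1{kE}\Bigl(\frac k2\,p\cdot\dd q-q\cdot\dd p\Bigr).
$$
Euler's identity gives $\theta(\cD)=1$. Since $\dd\theta$ is a constant
multiple of the symplectic form, both its contraction with $\cD$ and its
Lie derivative along $\cD$ vanish on $Y$. Therefore
$\dd\theta=\sum_{i<j}c_{ij}\,\dd F_i\wedge\dd F_j$, with $c_{ij}$ in the
field $\KK$ of rational integrals of $\cD$.

Choose an irreducible hypersurface $Z\subset Y$ that is generically
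transverse to $\cD$. The zeros and poles of an integral are invariant
under the flow, so restriction embeds $\KK$ in $\CC(Z)$. Both fields
have transcendence degree $2N-2$, so this extension has a finite degree
$\nu$. Write $\theta|_Z=\sum b_i\,\dd F_i$ with $b_i\in\CC(Z)$. Then
$c_{ij}=\partial b_j/\partial F_i-\partial b_i/\partial F_j$. The trace
of $\CC(Z)/\KK$ commutes with the derivations $\partial/\partial F_i$.
Hence $\eta=\nu^{-1}\sum{\rm Tr}(b_i)\,\dd F_i$ satisfies
$\dd\eta=\dd\theta$ and $\eta(\cD)=0$.

Thus $\theta-\eta$ is a closed rational 1-form on a rational variety.
Any such form can be written as $\dd f+\sum c_i\,\dd f_i/f_i$. Indeed,
the first cohomology of the complement of a hypersurface in affine space
is spanned by the forms $\dd f_i/f_i$ of its components, and it is
computed by regular algebraic forms~\cite{Gro}. Evaluating $\theta-\eta$
on $\cD$ gives the hypothesis of lemma~4(ii). But $Y$ contains the
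trajectory $q=se$, $p=\dot se$ with $\dot s^2=2(E-V(e)s^k)$, on which
$t$ is not elementary by (\ref{cheb}).
\end{pf}

To locate the poles we use the Poincar\'e--Melnikov argument along a
loop in complex time (see~\cite{Koz}), in the following form.

\begin{stm}{Lemma 6}
Let $\cH_\ep$ be a rational family of Hamiltonians with $2N-1$ integrals
as in lemma~3. Let $C$ be a closed path in the $t$-plane, along which
the solutions of $\cH_0$ with initial data in an open set can be
continued. Suppose that near these solutions $\cH_\ep$ and another
family $G_\ep$ are holomorphic, also in $\ep$, and that
$\cH_\ep=G_\ep+\ep^n\Delta+O(\ep^{n+1})$ with $n\ge1$. Suppose that, for
small $\ep$, the solutions of $G_\ep$ return to their initial data along
$C$. Then $\cM=\oint_C\Delta\,\dd t$, computed on the solutions of
$\cH_0$ as a function of the initial data, satisfies
$\dd\cM\wedge\dd\cH_0=0$.
\end{stm}

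\begin{pf}
Let $\Psi_\ep$ be the continuation map of $\cH_\ep$ along $C$. Variation
of constants about the flow of $G_\ep$ gives
$F\circ\Psi_\ep=F+\ep^n\{F,\cM\}+O(\ep^{n+1})$ for any holomorphic $F$.
The integrals $F_\ep$ supplied by lemma~3 are single-valued, so they are
preserved by $\Psi_\ep$. Hence $\{F_0,\cM\}=0$. The Hamiltonian vector
fields of $\cM$ and $\cH_0$ thus annihilate the same $2N-1$ independent
functions, and are proportional.
\end{pf}

\begin{stm}{Proposition 7}
Let $\cU$ be MS and let $\Pi$ be a pole of order $m$. Then $m\ge2$ and
$\Pi$ lies in a hyperplane $\ell=0$. Moreover, there is a homogeneous
polynomial $P(x)$ of degree $m-2$ such that $\Pi$ is not a pole of
$\cU-P/\ell^m$.
\end{stm}

\begin{pf}
Let $o\in\Pi$ be a smooth point of the polar set. Let $\gamma_v$ be the
geodesic leaving $o$ with a velocity $v$ transverse to $\Pi$, and put
$\mu(v)=\Res_{t=0}\,\cU(\gamma_v(t))$. The Taylor coefficients of
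$\gamma_v$ are polynomial in $v$, so $\mu$ is rational; it is
homogeneous of degree $-1$. Apply lemma~6 to $\cH_\ep=\cT+\ep^2\cU$,
whose integrals are $F(q,p/\ep)$, with $G_\ep=\cT$ and $C$ a small
circle around $t=0$. It shows that $\mu$ is locally a function of
$v\cdot v$. By homogeneity, $\mu(v)^2\,v\cdot v$ is constant. For
$N\ge2$ the polynomial $v\cdot v$ is not a square, so $\mu=0$.

For $\ka\ne0$ we pass to flat geometry by central projection, as
in~\cite{Higgs}. Number the coordinates so that $X_0\neq0$ at $o$, and
use the local coordinates $X_i/X_0$. Geodesics become straight lines.
Since $X_0\dot X_i-X_i\dot X_0$ is constant on a geodesic,
$\dd s=\dd t/X_0^2$ defines an affine parameter on the line. Put
$V=X_0^2\,\cU$, or $V=\cU$ if $\ka=0$. In all cases, near $o$, the form
$V\dd s$ has zero residue on each line transverse to $\Pi$.

In affine coordinates $(y,\xi)$ near a generic point of $\Pi$, write
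$V=f/(y-g(\xi))^m$ with $f$ holomorphic and nowhere zero. If $g$ is not
affine, an affine change of coordinates gives
$g(s,0,\dots,0)=s^2+O(s^3)$. For small $\delta\neq0$, the line
$y=\delta^2$, $\xi=(s,0,\dots,0)$ meets $\Pi$ transversally near
$s=\delta$, with residue
$$
\delta^{1-2m}\bigl(f(0)\Res_{\tau=1}(1-\tau^2)^{-m}+O(\delta)\bigr).
$$
The residue in $\tau$ equals $(-1)^m2^{1-2m}\binom{-m}{m-1}\ne0$, a
contradiction. So $\Pi$ lies in a hyperplane, and we may take $g=0$.

Let $\sum_{j=1}^mu_j(\xi)y^{-j}$ be the principal part of $V$. Its
residue on the line $s\mapsto(s,\xi+sv)$ is
$$
\sum_{j=1}^m\frac{(v\cdot\partial)^{j-1}u_j(\xi)}{(j-1)!}=0 .
$$
Separating the degrees in $v$, we find that $u_1=0$ and that $u_j$ is a
polynomial of degree at most $j-2$. Returning to $\cU$ and to the
coordinates $x$ gives $P/\ell^m$.
\end{pf}

\begin{stm}{Proposition 8}
Let $\cU$ be MS and let a non-isotropic hyperplane $\Pi=\{\ell=0\}$ be a
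pole. Then $\cU-\beta/\ell^2$ has no pole along $\Pi$ for some constant
$\beta\ne0$, and $\cU$ is invariant under the reflection in $\Pi$.
\end{stm}

\begin{pf}
Normalize $a\cdot a=1$. Take the chart (\ref{chart}) at a generic
$o\in\Pi$, with $\ell=q_1/\rho$; the reflection is $q_1\mapsto-q_1$. The
leading part $\cU_o$ is a multiple of $q_1^{-m}$. By (\ref{zoom}) and
proposition~5, $m\le2$. Proposition~7 now gives the first assertion, so
$$
\cU=\beta\rho^2/q_1^2+\cU_++\cU_-
$$
with $\cU_\pm$ regular at $o$ and respectively even and odd in $q_1$.
Suppose that $\cU_-\ne0$. As $o$ is generic,
$\cU_-=q_1^{2j+1}(b+O(q))$ with $j\ge0$ and $b\ne0$. Put
$h_1=\frac12p_1^2+\beta/q_1^2$, and let $q',p'$ be the remaining
variables. Then $\cH_\ep=\ep^2\cH(\ep q,p/\ep)$ satisfies
\begin{align*}
\cH_\ep&=G_\ep+\ep^{2j+3}\,b\,q_1^{2j+1}+O(\ep^{2j+4})\\
G_\ep&=\rho(\ep q)^2\bigl(h_1+\tfrac12p'\cdot p'\bigr)+\ep^2\cU_+(\ep q).
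\end{align*}
On a solution of $\cH_0=h_1+\frac12p'\cdot p'$ with $h_1\ne0$ we have
$q_1^2=2h_1(t-t_0)^2+\beta/h_1$. Fix one such solution and a circle $C$
enclosing both zeros of this polynomial, and take nearby initial data.

The functions $q_1^2$, $q_1p_1$, $h_1$ span $sl(2)$, and $G_\ep$ is
holomorphic in $q_1^2,h_1,q',p'$. So the equations of $G_\ep$ for
$(q_1^2,q_1p_1,h_1,q',p')$ form a closed holomorphic system, which is
linear at $\ep=0$. For small $\ep$ its solutions are holomorphic on the
closed disc bounded by $C$, and $q_1^2$ has two zeros inside $C$ and
none on it. Hence $q_1$ and $p_1$ are single-valued along $C$, and
lemma~6 applies. Expanding at $t=\infty$ gives
$$
\cM=b\oint_Cq_1^{2j+1}\dd t=\pm2\pi\ii\,b\binom{j+\frac12}{j+1}
(2h_1)^{j+\frac12}\Bigl(\frac{\beta}{2h_1^2}\Bigr)^{j+1}.
$$
This is a non-zero multiple of $h_1^{-j-3/2}$. Since $N\ge2$, we have
$\dd h_1\wedge\dd\cH_0\ne0$, which contradicts lemma~6.
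\end{pf}

So far the potential could be complex. Reality enters in the next step.

\begin{stm}{Proposition 9}
If $\cU$ is real and MS, every pole that lies in an isotropic hyperplane
is horospherical.
\end{stm}

\begin{pf}
Let $\Pi\subset\{\ell=0\}$ be a counterexample. The real and imaginary
parts of $\ell$, in the coordinates $x$, have linearly independent
normals, which are orthogonal and of equal norm. In Lorentz signature
this forces them to be spacelike. So for any $\ka$, after a real
isometry, we may take $\ell=z$, where
$$
z=x_1+\ii x_2\qquad w=x_1-\ii x_2 .
$$
Let $L$ be the component of $\{x_1=x_2=0\}\subset\Sigma$ contained in
$\Pi$. Its real points are Zariski dense in it. By proposition~7, the
poles containing $L$ are $\Pi$, its conjugate in $\{w=0\}$, and possibly
some non-isotropic hyperplanes $z+\alpha_lw=0$ with $\alpha_l\ne0$. The
principal part along $\Pi$ is
$$
P/z^m=\sum_{i\ge0,\ j\ge i+2}c_{ij}\,w^iz^{-j}
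$$
where the $c_{ij}$ are homogeneous polynomials in $x_0,x_3,\dots,x_N$.
Let $k\ge2$ be the largest value of $j-i$ with $c_{ij}\ne0$. Choose a
real point $o\in L$ that lies on no further pole and at which no
non-zero $c_{ij}$ vanishes. Subtracting from $\cU$ the principal parts
along the listed poles leaves a function regular at $o$. The
differentials $\dd x_1,\dd x_2$ are orthonormal at $o$. So, by
(\ref{zoom}), the flat potential
$$
\cU_o=\sum_{j-i=k}\Bigl(c_{ij}(o)\frac{w^i}{z^j}
+\overline{c_{ij}(o)}\,\frac{z^i}{w^j}\Bigr)
+\delta_{k2}\sum_l\frac{b_l}{(z+\alpha_lw)^2}
$$
is MS, where the $b_l$ are constants.

Suppose that $k\ge3$. Then $\cU_o$ is real, regular and not identically
zero on the real unit circle of the $(x_1,x_2)$-plane. A maximum point
$e$ of $|\cU_o|$ on this circle contradicts proposition~5.

Suppose that $k=2$. Then $\cU_o=f(\zeta)/(zw)$, where $\zeta=z/w$ and
the rational function $f$ has poles at both $0$ and $\infty$. Let
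$J=x_1p_2-x_2p_1$. The energy $E$ of the motion in the $(x_1,x_2)$-plane
and $g=\frac12J^2+f(\zeta)$ are conserved, and
$\dd^2(zw)/\dd t^2=4E$. Take a generic trajectory, so that $E\ne0$,
$\zeta$ is not constant, and $g$ is not a critical value of $f$. Then
$zw$ is a quadratic polynomial in $t$, and $\zeta,J$ are algebraic in
$t$ by lemma~4(i). On the compact Riemann surface of $\CC(t,\zeta,J)$ the
equations of motion give
$$
\frac{\dd\zeta}{\zeta J}=\frac{2\ii\,\dd t}{zw}.
$$
The right side has a pole over each zero of $zw$. We claim that the left
side has none. Where $f(\zeta)=\infty$, which includes $\zeta=0,\infty$,
the factor $1/J$ vanishes and $\dd\zeta/\zeta$ has at most a simple
pole. Where $J=0$, the form equals $-\dd J/(\zeta f'(\zeta))$ with
$\zeta f'(\zeta)\ne0$. Elsewhere it is plainly regular. This is a
contradiction.
\end{pf}

\begin{pf}[Proof of theorem 2]
Sufficiency is proposition~1. Let $\cU$ be real and MS.

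{\em The root system.} Let $R\subset\CC^n$ be the set of unit normals
$\pm a$ of the non-isotropic poles, where $n=N+1$, or $n=N$ if $\ka=0$.
It is finite, and by proposition~8 it is preserved by the $s_a$. It is
also preserved by the complex conjugation $\tau$ defined by the real
coordinates $x$. The group $W$ generated by the $s_a$ acts on
$S={\rm span}_\CC R$ through a finite group. Averaging over that group
kills each $a\in R$, since $s_aa=-a$. So $S$ contains no non-zero fixed
vector, and in particular $S\cap S^\perp=0$. Therefore $W$ is finite,
and is conjugate in $O(n,\CC)$ to a subgroup of $O(n,\RR)$. It follows
that the dot product is real and positive definite on
${\rm span}_\RR R$.

Now $\tau$ is an orthogonal involution of ${\rm span}_\RR R$, and it
preserves $S^\perp$. Hence $\CC^n$ has an orthonormal basis with
$\tau e_j=\pm e_j$ in which all roots have real coordinates. The vectors
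fixed by $\tau$ are the real combinations of the $e_j$ with sign $+$ and
the $\ii e_j$ with sign $-$. Comparing signatures, all signs are $+$ if
$\ka\ge0$, and exactly one is $+$ if $\ka<0$. So $R$ is a root system in
$\RR^n$, after a real isometry when $\ka<0$.

For $\ka=0$ we must also choose the origin. No two poles are parallel,
since otherwise a translation across them would preserve the finite set
of poles. So the pole with normal $a$ is $a\cdot q=c_a$, with $c_a$
unique and therefore real. The function $\sum_a(a\cdot q-c_a)^2$ has a
unique minimum point on ${\rm span}_\RR R$. This point is fixed by the
reflection in every pole, so it lies on all of them, and we take it as
origin.

Let $\beta_a$ be the constants of proposition~8. They are $W$-invariant
because $\cU$ is, and $V_R$ is real because $\cU$ is. By
propositions~7--9, the function $\cU'=\cU-V_R$ is real, $W$-invariant,
and has only horospherical poles. This proves the last assertion of
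(iii). In all remaining cases $\cU'$ has no poles, so it is a polynomial
on $\Sigma$.

{\em The polynomial part for $\ka\ne0$.} Represent $\cU'$ by a
polynomial in $X$ of least degree $d$, and suppose that $d\ge1$. Its top
homogeneous part does not vanish identically on the irreducible cone
$X\cdot X=0$. Introduce coordinates $(y,\xi)$ on $\Sigma$ by
$$
X_0+\ii X_1=\frac1y\qquad X_0-\ii X_1=\frac{y^2+\xi\cdot\xi}y\qquad
(X_2,\dots,X_N)=\frac{\ii\,\xi}y
$$
so that $\dd X\cdot\dd X=-(\dd y^2+\dd\xi\cdot\dd\xi)/y^2$. The values
of $yX$ at $y=0$ cover a dense set of directions in the cone, and
$V_R=O(y^2)$ for generic $\xi$. Thus, for generic $\xi_0$,
$$
\lim_{\ep\to0}\ep^{2d}\,\cU(\ep^2y,\xi_0+\ep^2\xi)=c\,y^{-d}\qquad c\ne0 .
$$
The substitution is an isometry, and the factor $\ep^{2d}$ is absorbed
by rescaling the momenta. By lemma~3, the Hamiltonian
$\frac12y^2(p_y^2+p_\xi\cdot p_\xi)+cy^{-d}$ is MS. On a trajectory of
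zero energy with $p_\xi=(1,0,\dots,0)$ we have
$$
\frac{\dd\xi_1}{\dd y}=\frac1{\sqrt{-1-2c\,y^{-d-2}}}.
$$
Lemma~4(i) makes $\xi_1$ algebraic in $y$, contradicting (\ref{cheb}).
So $\cU'$ is constant, which proves (i) and (iii).

{\em The polynomial part for $\ka=0$.} If $\cU'$ had degree at least 3,
its top homogeneous part would be MS, as noted after (\ref{zoom}). A
maximum point of its absolute value on the real unit sphere would then
contradict proposition~5. So $\cU'=c+b\cdot q+\frac12q\cdot\Lambda q$
with $\Lambda$ real symmetric. By $W$-invariance, $b\perp R$ and each
root is an eigenvector of $\Lambda$. If $\Lambda=0$ we obtain
(\ref{lin}).

Otherwise, a translation orthogonal to $R$ puts $b$ in $\ker\Lambda$.
The motion splits over the eigenspaces $E_i$ of $\Lambda$, with
eigenvalues $\lambda_i$ and partial energies $h_i$. When $b^{(i)}=0$,
the function $\varrho_i=q^{(i)}\cdot q^{(i)}$ satisfies
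$\ddot\varrho_i=4h_i-4\lambda_i\varrho_i$. Take a generic trajectory.
For $\lambda_i\ne0$, $\varrho_i$ is a non-constant Laurent polynomial in
$\exp(2\ii\sqrt{\lambda_i}\,t)$. For $\lambda_i=0$, either $\varrho_i$
(if $b=0$) or $b\cdot q$ (if $b\ne0$) is a non-constant polynomial in
$t$. By lemma~4(i), any two of these functions are algebraically
dependent. But for $\mu,\nu\ne0$ the functions $t$ and ${\rm e}^{\mu t}$
are independent, while ${\rm e}^{\mu t}$ and ${\rm e}^{\nu t}$ are
dependent only if $\mu/\nu$ is rational. Hence $\ker\Lambda=0$ and
$\lambda_i=\lambda n_i^2$ with positive integers $n_i$, which is
(\ref{osc}).
\end{pf}

We close with the limits of theorem~2. Horospherical poles do occur. For
$\ka=-1$, the potential $(x_0-x_1)^{-2}$ is a limit of rescaled Lorentz
transforms of $x_1^{-2}$, so it is MS by lemma~3. Proposition~7
restricts the principal parts along such poles, but we have not
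classified the potentials that have them. It would be natural to ask
whether they are all limits of (\ref{cur}). The theorem also says
nothing about integrals that are transcendental in the coordinates, or
about algebraic potentials such as that of Kepler, for which branch loci
would have to be treated along with the poles.

\begin{thebibliography}{40}

\bibitem{Evans} Evans N W 1990 {\it Phys. Rev. A} {\bf 41} 5666

\bibitem{MPW} Miller W Jr, Post S and Winternitz P 2013
{\it J. Phys. A: Math. Theor.} {\bf 46} 423001

\bibitem{KSV} Kress J, Sch\"obel K and Vollmer A 2023
{\it J. Geom. Anal.} {\bf 33} 360

\bibitem{GGK} Goodwin S C W, Gover A R and Kress J M 2026
Superintegrable systems and the tractor connection, arXiv:2611.28568

\bibitem{GK} Gonera C and Kaszubska M 2013 Superintegrable systems on
spaces of constant curvature, arXiv:1311.0729

\bibitem{EWY} Escobar-Ruiz A M, Winternitz P and Yurdu\c{s}en \.I 2018
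General $N$th-order superintegrable systems separating in polar
coordinates, arXiv:1806.06849

\bibitem{MP} Marquette I and Parr A 2025 Polynomially superintegrable
Hamiltonians separating in Cartesian coordinates, arXiv:2502.06384

\bibitem{MPY} Maciejewski A J, Przybylska M and Yoshida H 2007 Necessary
conditions for partial and super-integrability of Hamiltonian systems
with homogeneous potential, arXiv:nlin/0701057

\bibitem{MPY2} Maciejewski A J, Przybylska M and Yoshida H 2010 Necessary
conditions for classical super-integrability of a certain family of
potentials in constant curvature spaces, arXiv:1004.3854

\bibitem{Woj} Wojciechowski S 1983 {\it Phys. Lett. A} {\bf 95} 279

\bibitem{CFS} Caseiro R, Fran\c{c}oise J-P and Sasaki R 2000
{\it J. Math. Phys.} {\bf 41} 4679

\bibitem{EV} Evans N W and Verrier P E 2008 {\it J. Math. Phys.}
{\bf 49} 092902

\bibitem{RTW} Rodr\'{\i}guez M A, Tempesta P and Winternitz P 2008
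{\it Phys. Rev. E} {\bf 78} 046608

\bibitem{HNY} Hakobyan T, Nersessian A and Yeghikyan V 2008 Cuboctahedric
Higgs oscillator from the Calogero model, arXiv:0808.0430

\bibitem{FH} Feigin M and Hakobyan T 2014 On Dunkl angular momenta
algebra, arXiv:1409.2480

\bibitem{HLN} Hakobyan T, Lechtenfeld O and Nersessian A 2014
Superintegrability of (generalized) Calogero models with oscillator or
Coulomb potential, arXiv:1409.8288

\bibitem{BHSS} Ballesteros A, Herranz F J, Santander M and Sanz-Gil T 2002
Maximal superintegrability on N-dimensional curved spaces,
arXiv:math-ph/0211012

\bibitem{Higgs} Higgs P W 1979 {\it J. Phys. A: Math. Gen.} {\bf 12} 309

\bibitem{CHLN} Correa F, Hakobyan T, Lechtenfeld O and Nersessian A 2016
Spherical Calogero model with oscillator/Coulomb potential: classical
case, arXiv:1604.00026

\bibitem{Tan} Taniguchi K 2003 On the symmetry of commuting differential
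operators with singularities along hyperplanes, arXiv:math-ph/0309011

\bibitem{HLNS} Hakobyan T, Lechtenfeld O, Nersessian A and Saghatelian A
2011 {\it J. Phys. A: Math. Theor.} {\bf 44} 055205

\bibitem{Heck} Heckman G J 1991 A remark on the Dunkl
differential-difference operators {\it Harmonic Analysis on Reductive
Groups} (Boston: Birkh\"auser) p 181

\bibitem{Eti} Etingof P 2007 {\it Calogero--Moser Systems and
Representation Theory} (Z\"urich: European Mathematical Society)

\bibitem{GIT} Mumford D, Fogarty J and Kirwan F 1994
{\it Geometric Invariant Theory} 3rd edn (Berlin: Springer)

\bibitem{Zig} Ziglin S L 1982 {\it Funct. Anal. Appl.} {\bf 16} 181

\bibitem{Ritt} Ritt J F 1948 {\it Integration in Finite Terms}
(New York: Columbia University Press)

\bibitem{GT} Grigoriev Yu A and Tsiganov A V 2018 {\it Phys. Lett. A}
{\bf 382} 2092

\bibitem{Gro} Grothendieck A 1966 {\it Publ. Math. IH\'ES} {\bf 29} 95

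\bibitem{Koz} Kozlov V V 1996 {\it Symmetries, Topology and Resonances in
Hamiltonian Mechanics} (Berlin: Springer)

\end{thebibliography}
\end{document}
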